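\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{rema}[prop]{Remark}
\numberwithin{equation}{section}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\hn}{\widehat\nabla}
\newcommand{\p}{\partial}

\begin{document}

\title[Cusps that cannot be closed]{Conformally compact Einstein $4$-manifolds and cusps that cannot be closed}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Einstein fillings of conformal $3$-manifolds just beyond the range of nonnegative Yamabe constant. We first prove that a thin, almost hyperbolic neck in a complete spin Einstein $4$-manifold must continue forever as a cusp, unless an antiperiodic loop bounds behind it. We then derive a global uniqueness theorem: each conformal class near a flat $3$-torus has exactly one complete spin Einstein filling in which no antiperiodic loop bounds. This filling has a cusp. In particular, an open set of conformal classes on $T^3$ has no compact spin filling that induces the periodic spin structure.
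\end{abstract}

\maketitle

\section{Introduction}

\subsection{The filling problem}

Let $X$ be a connected $4$-manifold with a complete metric $g$ satisfying
\[
\Ric[g]=-3g .
\]
In this paper ``Einstein'' always refers to this equation. An end of $X$ is \emph{conformally compact} if it is a collar $(0,\epsilon)\times M$ over a closed connected $3$-manifold, with first coordinate $\rho$, and $\rho^2g$ extends to a smooth metric on $[0,\epsilon)\times M$. The conformal class $[h]$ induced on $M$ is its \emph{conformal infinity}, and we call $(X,g)$ a \emph{filling} of $(M,[h])$. We make no assumption on the other ends. If $X$ is the interior of a compact manifold and all its ends are conformally compact, $(X,g)$ is a conformally compact Einstein (CCE) manifold.

The existence and uniqueness of fillings is a basic question both in conformal geometry \cite{FG} and in the AdS/CFT correspondence. Graham and Lee \cite{GL} filled the conformal classes near the round sphere. Chang, Ge and Qing \cite{CG,CGQ} developed a compactness theory for conformal infinities of positive Yamabe type, and used it to show that the Graham--Lee metrics in dimension four are globally unique. Building on the later work \cite{CG2}, Mazurowski, Wang, Yao and Zhou \cite{MWYZ} and Loren \cite{Lo} showed that every positive class on $S^3$ is filled on the ball. In higher dimensions, Gursky and Han \cite{GH} found positive classes on $S^7$ with no filling on the ball.

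Positivity prevents the filling from collapsing \cite{LQS}. Without it, compactness fails already for a flat metric $\gamma$ on $T=T^3$. The hyperbolic cusp
\[
c_\gamma=dt^2+e^{2t}\gamma\quad\text{on }\R\times T
\]
fills $(T,[\gamma])$. It is a limit of infinitely many CCE metrics on $D^2\times T^2$ with the same conformal infinity \cite{An03}. These are the Dehn fillings of the cusp by the soliton of Horowitz and Myers \cite{HM}. Further degenerations to cusps were constructed by Craig \cite{Cr} and by Li and Liu \cite{LL}.

A Dehn filling is not the only conceivable way to close a cusp. For instance, Fu, Hein and Jiang \cite{FHJ} close complex hyperbolic cusps by means of hyperk\"ahler gravitational instantons. It is natural to ask which caps can close a real hyperbolic cusp.

\subsection{Statement of new results}

Given a spin structure on the flat torus $T$, the holonomy of its spinor bundle is a homomorphism $\sigma:H_1(T;\mathbb Z)\to\{\pm1\}$. A loop is \emph{periodic} if $\sigma=1$ on it, and \emph{antiperiodic} otherwise. The spin structure is periodic if $\sigma\equiv1$. For a torus $T$ in a spin $4$-manifold $\Omega$, or at its boundary, we consider the condition
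\begin{itemize}
\item[(P)] every loop in $T$ that is null-homologous in $\Omega$ is periodic.
\end{itemize}
It holds whenever the induced spin structure is periodic, and it holds for every spin structure on $\R\times T$. It fails for a Dehn filling, whose meridian is antiperiodic.

Our first result is a global uniqueness theorem near flat tori. Every class on $T$ which contains no flat metric has negative Yamabe constant, so the compactness theory above does not apply.

\begin{theo}\label{main}
Each flat metric $h_0$ on $T$ has a $C^\infty$ neighborhood $\mathcal U$ with the following property. For every $h\in\mathcal U$ there is exactly one spin filling $(X,g)$ of $(T,[h])$ satisfying {\rm (P)}, up to isometries which extend to the identity on $T$. The manifold $X$ is diffeomorphic to $\R\times T$, and its second end is asymptotic to a hyperbolic cusp.
\end{theo}

The existence of the cusp metric was observed by Anderson \cite{An06}, and we include a short proof. What is new is that there is no other such filling, whatever its topology or its other ends.

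\begin{coro}\label{nonexist}
Let $\overline X$ be a compact spin $4$-manifold with a boundary component $T$ satisfying {\rm (P)}. Then no CCE metric on $X$ induces $[h]$ on $T$ for any $h\in\mathcal U$. This applies to every spin $\overline X$ with $\p\overline X=T$ and signature $\equiv8\pmod{16}$.
\end{coro}

The last sentence holds because the periodic structure is the only spin structure on $T$ with nonzero Rokhlin invariant \cite{Ki}. An example is the complement of a neighborhood of a regular fiber in a rational elliptic surface.

Theorem \ref{main} rests on a statement which does not involve the conformal infinity. An \emph{$(\varepsilon,\gamma)$-neck} in $(X,g)$ is an embedding of $[-5,5]\times T$ on which $|g-c_\gamma|_{c_\gamma}\le\varepsilon$. If its central torus separates $X$, the \emph{inner side} is the closure of the component containing $\{t<0\}$.

\begin{theo}\label{noclosing}
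Let $\mathcal K$ be a compact set of flat metrics on $T$. There are $\varepsilon_0,\ell_0>0$ with the following property. Suppose that a complete Einstein $4$-manifold contains a separating $(\varepsilon,\gamma)$-neck with
\[
\varepsilon\le\varepsilon_0,\qquad \ell^{-2}\gamma\in\mathcal K\ \text{ for some }\ \ell\le\ell_0 .
\]
If its inner side $\Omega$ is spin and satisfies {\rm (P)}, then $\Omega$ is a cusp. More precisely, $\Omega\cong(-\infty,0]\times T$, and in suitable coordinates
\[
|g-c_{\gamma'}|_{C^{10}}\le C(\varepsilon+\ell^2)e^{2t}
\]
for a flat metric $\gamma'$ with $|\gamma'-\gamma|_\gamma\le C(\varepsilon+\ell^2)$.
\end{theo}

\begin{coro}\label{degeneration}
Suppose that closed or conformally compact spin Einstein $4$-manifolds $X_i$ converge smoothly, in the pointed sense, to a manifold with an end asymptotic to a cusp $c_\gamma$. Then, for large $i$, some antiperiodic loop in the cusp torus is null-homologous in $X_i$. In particular the torus cannot carry the periodic spin structure.
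\end{coro}

\begin{rema}\rm
We comment on the scope of these results.
\begin{itemize}
\item The Dehn fillings show that (P) cannot be dropped from either theorem.
\item The spinor method of Witten \cite{Wi} and Andersson--Dahl \cite{AD} gives rigidity when the boundary is exactly flat. That rigidity does not imply Theorem \ref{main} by a limit argument. Compact fillings of nearby classes could converge to the cusp and close up farther and farther away, as Dehn fillings do. Theorem \ref{noclosing} excludes this at every depth.
\item The main open problem in dimension four is whether every conformal class on $S^3$, of either Yamabe sign, has a filling. We do not settle it. A $3$-torus in the $4$-ball never satisfies (P), so our method does not exclude cusps there.
\end{itemize}
\end{rema}

The proof of Theorem \ref{noclosing} alternates two steps. A thin neck is almost invariant under translations of the torus. Its constraint equation then bounds the mean curvature from below, while a spinorial inequality bounds it from above. Together they force the neck to be hyperbolic up to a high power of its diameter. This accuracy is enough for an almost Killing spinor to carry the hyperbolic geometry a definite distance inward, where a thinner neck appears.

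Section \ref{prelim} collects the tools we need. In Section \ref{collar} we estimate a filling near infinity without any sign condition on the Yamabe constant. Section \ref{necks} proves Theorem \ref{noclosing} and Corollary \ref{degeneration}, and Section \ref{uniq} proves Theorem \ref{main}.

\section{Preliminaries}\label{prelim}

Norms on $I\times T$ are computed on the universal cover, so local estimates do not depend on the size of the torus. We write $W$ for the Weyl tensor.

\subsection{Normal coordinates}

Let $h$ represent the conformal infinity of an end, and let $P$ be its Schouten endomorphism. Near infinity one has \cite{FG}
\begin{equation}\label{normal}
g=x^{-2}(dx^2+h_x),\qquad h_x=h-x^2h(P\cdot,\cdot)+O(x^3).
\end{equation}
We compare $g$ with the model
\[
g^h=x^{-2}\Big(dx^2+h\big((I-\tfrac12x^2P)\,\cdot\,,(I-\tfrac12x^2P)\,\cdot\,\big)\Big).
\]
The radial sectional curvatures of $g^h$ equal $-1$. Its curvature tensor differs from the hyperbolic one by $O(x^3)$, with all covariant derivatives. Hence $|W|_g=O(x^3)$, with a constant which for now depends on $g$.

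Put $t=-\log x$, and let $S=I+B$ be the shape operator of the level sets with respect to $\p_t$. The Riccati equation reads
\begin{equation}\label{riccati}
x\p_xB=2B+B^2+E,\qquad E=W(\cdot,\p_t)\p_t .
\end{equation}
The tensor $B^h$ of $g^h$ solves \eqref{riccati} with $E=0$, and $B-B^h=O(x^3)$. Let $h$ range over a compact set. By Gronwall's inequality there are $\mu_0,s_1>0$ such that, if $s\le s_1$ and $|W|\le\mu_0(x/s)^{5/2}$ for $x<s$, then
\begin{equation}\label{ode}
|B-B^h|+|g-g^h|\le Cx^2\int_0^x\xi^{-3}\sup_{\{x=\xi\}}|W|\,d\xi\qquad\text{for }x<s .
\end{equation}

We shall follow normal geodesics in the direction of $-\p_t$. Convexity keeps them from colliding.

\begin{lemm}\label{convex}
Suppose that the normal exponential map of a closed hypersurface is an embedding before time $\tau$ and a local diffeomorphism at time $\tau$. Suppose that at time $\tau$ the shape operator $S$, taken with respect to the backward normal, is positive. Then the map is an embedding slightly beyond time $\tau$.
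\end{lemm}

\begin{proof}
Otherwise two sheets meet at a point $q$ at time $\tau$. Let $d_1,d_2$ be the corresponding smooth distance functions near $q$. If $\nabla d_1+\nabla d_2\ne0$ at $q$, both functions decrease in the direction $-\nabla d_1-\nabla d_2$. If $\nabla d_1=-\nabla d_2$, both decrease to second order along a geodesic tangent to the sheets, because their Hessians there are $-S<0$. In either case some point near $q$ has two preimages at times before $\tau$, a contradiction.
\end{proof}

\subsection{From $C^0$ estimates to higher derivatives}

Normal coordinates lose derivatives. The next lemma, a standard use of harmonic coordinates, recovers them. Fix $k=30$.

\begin{lemm}\label{smooth}
There are $k'$, $\delta_0$ and $C$ with the following property. Let $\tilde g$ be $c_\gamma$, or $g^h$ with $x$ small, on a slab $I\times M$. Let $w\le\delta_0$ be a constant, or a constant multiple of $x^a$ with $0<a\le3$. Assume that the curvature tensor of $\tilde g$ is within $w$ of the hyperbolic one in $C^{k'}$, and that $g$ is an Einstein metric on the slab with $|g-\tilde g|\le w$. Then, on the slab shortened by $1$ at each finite end, there is an embedding $F$ with
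\[
d(F(p),p)\le Cw,\qquad |F^*g-\tilde g|_{C^k}\le Cw .
\]
\end{lemm}

\begin{proof}
Work on a ball of small fixed radius in the universal cover. There we may regard $\tilde g$ as hyperbolic, up to an error $O(w)$. Balls of $g$ have almost Euclidean volume, so $g$ has a uniform harmonic radius \cite{An90}.

Let $\tilde u$ be harmonic coordinates for $\tilde g$, and let $u$ be the $g$-harmonic map to $\R^4$ with the same boundary values. The $L^p$ theory gives $\|u-\tilde u\|_{W^{1,8}}\le Cw$. The matrix $\langle\nabla u^a,\nabla u^b\rangle_g$ is uniformly Lipschitz in the interior and is within $Cw$ of $\tilde g^{ab}$ in $L^8$. So $u$ is a coordinate system on a smaller ball. In the coordinates $u$ and $\tilde u$, the two metrics solve the same elliptic system up to $O(w)$, and differ by $O(w)$ in $L^8$. They therefore differ by $O(w)$ in $C^{k+4}$. Thus $F_0=u^{-1}\circ\tilde u$ has the required properties locally.

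To obtain a global map, let $G(p)$ be the $\tilde g$-center of mass of the measure $\chi(d_g(p,\cdot)^2)\,dv_g$, where $\chi$ is a fixed bump function of small support. If $g=\tilde g$ is hyperbolic, then $G$ is the identity by symmetry. In the chart $F_0$, the averaging kernel is $O(w)$-close to the hyperbolic one in $C^{k+1}$, and the map being averaged is $O(w)$-close to the identity in $C^0$. Hence $G\circ F_0$ is $O(w)$-close to the identity in $C^{k+1}$. Since $G$ commutes with deck transformations, we may take $F=G^{-1}$.
\end{proof}

We call the resulting coordinates \emph{smoothed}. Suppose that two smoothed charts have error $\delta$, and that their transition map moves points by at most $\delta$. The transformation law for the Christoffel symbols then shows that the transition map is $C\delta$-close to the identity in $C^k$. Such charts can be patched by a cutoff function, with error $C\delta$ in $C^{k-1}$.

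\subsection{Volume ratios}

For a point $p$ of a filling, let
\[
\theta(p)=\lim_{R\to\infty}\frac{\operatorname{vol}B(p,R)}{\operatorname{vol}B_{\mathbb H^4}(R)}\le1 .
\]
The following lemma goes back to Dutta--Javaheri \cite{DJ} and Li--Qing--Shi \cite{LQS}. We use the form proved in \cite[Sections 3--5]{MWYZ}.

\begin{lemm}\label{testfunction}
Let $r=d(p,\cdot)$. The limit $v=\lim_{x\to0}x^{-1/2}e^{-r/2}$ is a positive Lipschitz function on $M$, and
\[
-\Delta_hv+\tfrac18R_hv\le3v^5\ \text{ weakly},\qquad
\int_Mv^6\,dv_h\le\frac{2\pi^2}{8}\,\theta(p).
\]
\end{lemm}

The proof uses only the expansion \eqref{normal} on a collar and comparison geometry on $X$. It is therefore unaffected by other ends and by the sign of the Yamabe constant. We recall it briefly.

The function $V=x^{-1/2}e^{-r/2}$ is Lipschitz up to $x=0$, with $V_x/x$ bounded. The inequality $\Delta r\le3\coth r$ becomes
\[
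x\p_x(V_x/x)+\Delta_hV-\tfrac18R_hV+o(1)\ge-3V^5
\]
in the sense of distributions. Averaging against $dx/x$ as $x\to0$ removes the first term and gives the first assertion. The second follows by integrating the volume form over the part of $B(p,R)$ in the collar.

\subsection{A spinorial inequality}

Let $\Omega$ be a complete spin Einstein $4$-manifold with compact boundary $N$. Let $\nu$ be the outward normal and $H=\tr S$ the mean curvature. Let $\Sigma=\Sigma^+\oplus\Sigma^-$ be the spinor bundle, twisted by a flat Hermitian line bundle. With the convention $Y\cdot Y\cdot=-|Y|^2$, put
\[
\hn_Y\psi=\nabla_Y\psi-\tfrac i2Y\cdot\psi,\qquad
\widehat D=\sum e_a\cdot\hn_a=D+2i .
\]
Along $N$, let $\pi_\pm$ be the projections onto the $\pm1$ eigenspaces of $i\nu\,\cdot$. Each eigenspace is a copy of the twisted spinor bundle of $N$. The boundary Dirac operator $D_N$ is self-adjoint and interchanges them.

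The inequality below is a form of the one of Hijazi, Montiel and Rold\'an \cite{HMR}.

\begin{lemm}\label{witten}
Assume $H\ge1$. For every smooth $\phi=\pi_+\phi$ on $N$ there is a smooth $\psi$ on $\Omega$ with $\widehat D\psi=0$, $\pi_+\psi=\phi$, and
\begin{equation}\label{W}
\int_\Omega|\hn\psi|^2+\int_N|\pi_-\psi|^2\le\int_N\Big(|D_N\phi|^2-\tfrac12(H-3)|\phi|^2\Big).
\end{equation}
Moreover, $\zeta=\hn\psi$ satisfies
\begin{equation}\label{zeta}
D\zeta=-i\zeta,\qquad |W|\min(|\psi^+|,|\psi^-|)\le C(|\nabla\zeta|+|\zeta|).
\end{equation}
\end{lemm}

\begin{proof}
If $\pi_\pm\xi=0$ on $N$, integration by parts gives
\[
\int_\Omega|(D\pm2i)\xi|^2=\int_\Omega(|D\xi|^2+4|\xi|^2)+2\int_N|\xi|^2 .
\]
These two boundary problems are elliptic and adjoint to each other, and $\Omega$ is complete. So both are invertible on $L^2$; see \cite{BB}. This produces $\psi$.

Since the scalar curvature is $-12$, the Lichnerowicz formula gives
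\begin{align*}
\int_\Omega|\hn\psi|^2
&=\int_N\Big(\operatorname{Re}\langle D_N\psi,\psi\rangle-\tfrac H2|\psi|^2+\tfrac32\langle i\nu\cdot\psi,\psi\rangle\Big)\\
&=\int_N\Big(2\operatorname{Re}\langle D_N\phi,\pi_-\psi\rangle-\tfrac{H-3}2|\phi|^2-\tfrac{H+3}2|\pi_-\psi|^2\Big).
\end{align*}
Now \eqref{W} follows from $2ab\le a^2+b^2$ and $H\ge1$.

The curvature $\widehat R(Y,Z)$ of $\hn$ is Clifford multiplication by a fixed multiple of the $2$-form $W(Y,Z)$. In particular $\sum_ae_a\cdot\widehat R(e_a,Z)=0$. Combining this with
\[
\hn_a\zeta_b-\hn_b\zeta_a=\widehat R(e_a,e_b)\psi,\qquad \sum e_a\cdot\zeta_a=0,
\]
we obtain $D\zeta=-i\zeta$. Finally, a self-dual or anti-self-dual $2$-form acts on the corresponding half-spinors as a similarity. This gives the estimate for $W$.
\end{proof}

Condition (P) enters as follows. If $N=T$ satisfies (P), then $\sigma$ factors through the image of $H_1(T)$ in $H_1(\Omega)$. Since $U(1)$ is divisible, $\sigma$ extends to a character of $H_1(\Omega)$. We always twist by the corresponding flat line bundle, so that the twisted spinor bundle of the flat torus has trivial holonomy. Consequently, if the metric of $N$ is within $\delta$ of a flat metric in $C^1$, there is a section
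\begin{equation}\label{phi}
\phi=\pi_+\phi,\qquad|\phi|=1,\qquad|\nabla^N\phi|\le C\delta .
\end{equation}
As $i\nu\,\cdot$ interchanges $\Sigma^+$ and $\Sigma^-$, we have $|\phi^+|^2=|\phi^-|^2=\frac12$.

We also record the Gauss equation, where $S^\circ$ is the trace-free part of $S$:
\begin{equation}\label{gauss}
\tfrac23H^2=6+R_N+|S^\circ|^2 .
\end{equation}

\section{A uniform collar: blow-up at infinity}\label{collar}

The compactness theorems in \cite{CGQ,CG2,MWYZ} assume positivity, so we prove here the local estimate that we need. We begin with a linear Liouville theorem on the half-space $\{(x,y):x>0,\ y\in\R^3\}$.

\begin{lemm}\label{liouville}
Let $\kappa$ be a solution of the linearized Einstein equation on $\mathbb H^4$ with $|\nabla^j\kappa|\le Cx^{5/2}$ for $j\le4$. Then its linearized Weyl tensor vanishes.
\end{lemm}

\begin{proof}
The tensor $\bar\kappa=x^2\kappa$ is a perturbation of the Euclidean metric with $|\p^j\bar\kappa|\le Cx^{5/2-j}$. Let $Z$ be $x^{-1}$ times its linearized Weyl tensor. By the Bianchi identity and conformal covariance, $Z$ is divergence-free for the Euclidean metric. So its components are harmonic, and $|Z|\le Cx^{-1/2}$.

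Let the index $0$ refer to $x$, and $a,b,c$ to $y$. Every term of $xZ_{0abc}$ is a second derivative of $\bar\kappa$ with at least one derivative in $y$. The convolution of $Z_{0abc}$ in $y$ with a test function is therefore $O(x^{1/2})$, and it is also $O(x^{-1/2})$. It is a bounded harmonic function with zero boundary values, so it vanishes. Thus $Z_{0abc}=0$.

The divergence equation now gives $\p_xZ_{0a0b}=0$. Letting $x\to\infty$, we get $Z_{0a0b}=0$. These components determine $Z$.
\end{proof}

\begin{prop}\label{collarprop}
Let $\mathcal C$ be a $C^\infty$-compact set of metrics on a closed $3$-manifold $M$. There are $s_0,C>0$ such that, for every filling of $(M,[h])$ with $h\in\mathcal C$, the coordinates \eqref{normal} embed $(0,s_0]\times M$, and there
\[
|W|+|g-g^h|\le Cx^{5/2}.
\]
\end{prop}

\begin{proof}
Take $\mu_0$ in \eqref{ode} so small that Lemma \ref{smooth} applies. Let $s\le s_1$ be the largest number such that the coordinates embed $(0,s)\times M$ and $|W|\le\mu_0(x/s)^{5/2}$ there. It is positive because $|W|=O(x^3)$. By \eqref{ode}, it suffices to bound $s$ from below. Suppose instead that $s\to0$ along a sequence of fillings. We omit the index of the sequence.

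\medskip\noindent
{\it Step 1. For every $R$, the Weyl tensor tends to zero uniformly on the $R$-neighborhood of $\{x\le s/2\}$.}

Let $p=(x_p,y_p)$ with $x_p\le s/2$, and let $v$ be the function of Lemma \ref{testfunction}. Joining $p$ to infinity by a horizontal and then a vertical path, we find $v^2\ge c/x_p$ on $B_h(y_p,x_p)$.

Let $\varphi$ be a logarithmic cutoff equal to $1$ on this ball and supported in $B_h(y_p,\sqrt{x_p})$. Then $\|\nabla\varphi\|_{L^3}\to0$ and $\|\varphi v\|_{L^6}\ge c$. Testing the inequality for $v$ with $\varphi^2v$ gives
\[
\int|\nabla(\varphi v)|^2\le3\int\varphi^2v^6+o(1)\|v\|_{L^6}^2
\le\tfrac34(2\pi^2\theta(p))^{2/3}\|\varphi v\|_{L^6}^2+o(1).
\]
By the sharp Euclidean Sobolev inequality, the left side is at least
\[
(1-o(1))\tfrac34(2\pi^2)^{2/3}\|\varphi v\|_{L^6}^2 .
\]
Hence $\theta(p)\to1$. By Bishop--Gromov, every ball about $p$ has almost hyperbolic volume. So $(X,g,p)$ converges smoothly to $\mathbb H^4$ \cite{CC,Co,An90}. This proves Step 1.

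\medskip\noindent
{\it Step 2. The number $\mu=\sup_{x<s}(s/x)^{5/2}|W|$ tends to zero.}

Suppose that $\mu\ge c>0$, and choose $q=(x_q,y_q)$ at which half of the supremum is reached. By Step 1, $x_q/s\to0$. Put $\epsilon=\mu(x_q/s)^{5/2}$, so that $x_q^3=o(\epsilon)$.

Center the coordinates at $y_q$ and divide them by $x_q$. Then $g^h$ converges to the hyperbolic metric on the half-space. Its Weyl tensor and $\Ric[g^h]+3g^h$ are locally $o(\epsilon)$. By \eqref{ode} and Lemma \ref{smooth}, in smoothed coordinates
\[
|g-g^h|_{C^k}\le C\epsilon x^{5/2}.
\]
So a subsequence of $(g-g^h)/\epsilon$ converges to a tensor $\kappa$ as in Lemma \ref{liouville}. Its linearized Weyl tensor has norm at least $1/2$ at $(1,0)$, a contradiction.

\medskip\noindent
{\it Step 3. A contradiction.}

By Step 2 and \eqref{ode}, $B\to0$ on $\{x<s\}$. By Step 1 and \eqref{riccati}, both $W$ and $B$ tend to zero along the normal geodesics up to $x=2s$. So there are no focal points, and $S>0$. By Lemma \ref{convex}, the coordinates embed $(0,2s)\times M$. Steps 1 and 2 also give $|W|\le\mu_0(x/2s)^{5/2}$ there. This contradicts the maximality of $s$.
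\end{proof}

\section{On necks and cusps}\label{necks}

In this section $\Omega$ is the inner side of the neck under consideration. It is spin and satisfies (P). We write $\gamma=\ell^2\gamma_1$, where $\ell\le1$ and $\gamma_1$ lies in a compact set of flat metrics. Constants may depend on this set, but not on $\ell$.

\subsection{A thin neck is very nearly hyperbolic}

\begin{lemm}\label{improve}
If $\varepsilon$ and $\ell$ are small enough, an $(\varepsilon,\gamma)$-neck has coordinates on $[-3,3]\times T$ in which
\[
|g-c_{\gamma'}|_{C^2}\le\ell^{10},\qquad|\gamma'-\gamma|_\gamma\le C\varepsilon ,
\]
with $\gamma'$ flat. They differ from the given coordinates by a displacement of at most $C\varepsilon$.
\end{lemm}

\begin{proof}
By Lemma \ref{smooth} we may assume $|g-c_\gamma|_{C^{30}}\le C\varepsilon$ on $[-4,4]\times T$. Let $\bar g$ be the average of $g$ over the translations of $T$.

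A function of mean zero on $(T,\gamma)$ is bounded by $C\ell$ times the supremum of its gradient, and its partial derivatives again have mean zero. Iterating this gives
\[
|g-\bar g|_{C^4}\le C\ell^{26}.
\]
Pass to $\bar g$-normal coordinates about $N=\{t=0\}$. This change commutes with translations and is $C\varepsilon$-close to the identity. We now have $\bar g=dt^2+\gamma(t)$ with each $\gamma(t)$ flat, and we put $\gamma'=\gamma(0)$.

The shape operator $\bar S$ of $\bar g$ is constant on each torus. Since $\bar g$ is Einstein up to $O(\ell^{26})$, its trace $\bar H$ satisfies
\begin{equation}\label{kasner}
\tfrac23\bar H^2=6+|\bar S^\circ|^2+O(\ell^{26}),\qquad
\p_t\bar S+\bar H\bar S=3I+O(\ell^{26}).
\end{equation}
Apply Lemma \ref{witten} on $N$ to the spinor \eqref{phi}, with $\delta=C\ell^{26}$. The left side of \eqref{W} is nonnegative, so $\bar H(0)\le3+C\ell^{26}$. The first equation in \eqref{kasner} then forces $\bar S(0)=I+O(\ell^{13})$. The second gives
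\[
\gamma(t)=e^{2t}\gamma'+O(\ell^{13})\quad\text{in }C^2\text{ for }|t|\le3 . \qedhere
\]
\end{proof}

\subsection{Extending a neck inward}

\begin{lemm}\label{extend}
For every $L\ge2$ there are $c,C>0$ with the following property. Suppose that $|g-c_\gamma|_{C^2}\le\delta\le c\ell^6$ on $[-3,3]\times T$. Then the normal exponential map of $N=\{t=0\}$ embeds $[-L,0]\times T$ in $\Omega$, and in these coordinates
\[
|g-c_\gamma|\le C\delta^{1/2}\ell^{-3}.
\]
On $[-2,0]\times T$ they differ from the given coordinates by a displacement of at most $C\delta$.
\end{lemm}

\begin{proof}
The last assertion, and the embedding on $[-2,0]\times T$, follow from the geodesic equation.

By the Riccati equation there is $\mu=\mu(L)>0$ with the following property, provided $c$ is small. As long as $|W|\le\mu$ along the normal geodesics and $t\ge-L$, we have $\frac12\le S\le2$, and the pulled back metric is within a factor $2$ of $c_\gamma$.

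Let $\tau\in[2,L]$ be maximal such that the normal exponential map embeds $(-\tau,0]\times T$ with $|W|\le\mu$. Call the image $A$. On $A$ we have $|t|=d(\cdot,N)$.

\medskip\noindent
{\it Step 1. An almost Killing spinor.}

Take $\phi$ as in \eqref{phi}, and let $\psi$ and $\zeta=\hn\psi$ be given by Lemma \ref{witten}. Then
\begin{equation}\label{energy}
\int_\Omega|\zeta|^2+\int_N|\psi-\phi|^2\le C\delta .
\end{equation}
Extend $\phi$ over $A$ by parallel transport along the normal geodesics. Then $i\p_t\cdot\phi=\phi$, so $\hn_{\p_t}(e^{t/2}\phi)=0$. Integrating along these geodesics and using \eqref{energy}, we obtain
\begin{equation}\label{close}
\int_A|\psi-e^{t/2}\phi|^2\le C\delta .
\end{equation}

\medskip\noindent
{\it Step 2. If $c$ is small, there is $r>0$ such that the harmonic radius is at least $r\ell$ at every $p\in\overline A$ with $d(p,N)\ge1$.}

Otherwise there is a sequence of examples with $\delta/\ell^6\to0$, and with points $p$ whose harmonic radius is $o(\ell)$. We may assume $\ell\to\ell_\infty\in[0,1]$. Rescale the metrics by $\ell^{-2}$.

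For each $\rho\le1$, the rescaled ball $B(p,\rho)$ lies in $\Omega$ and meets $A$ in a set of volume at least $c'\rho^4$. In particular the sequence does not collapse. By \cite{CN,BKN}, a subsequence of the unit balls converges to an Einstein orbifold with isolated singular points. The convergence is smooth on the regular set, which is connected. The limit $p_\infty$ of the points $p$ must be singular. So its local group $\Gamma\subset SO(4)$ is nontrivial and acts freely on $S^3$.

After rescaling, the integral of $|\zeta|^2$ is $O(\delta\ell^{-2})$ and the integral in \eqref{close} is $O(\delta\ell^{-4})$. Both tend to zero. Hence a subsequence of the spinors converges on the regular set to a solution of
\[
\nabla_Y\psi_\infty=\tfrac i2\ell_\infty\,Y\cdot\psi_\infty .
\]
This equation shows that $\psi_\infty$ is bounded and that $|\psi_\infty^\pm|$ are Lipschitz near $p_\infty$. By \eqref{close}, $|\psi_\infty^\pm|\ge e^{-L/2}/\sqrt2$ on a set which accumulates at $p_\infty$.

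Define a vector field $V$ by
\[
\langle V,Y\rangle=\operatorname{Re}\langle Y\cdot\psi_\infty^+,\psi_\infty^-\rangle .
\]
It has bounded covariant derivative, and $|V|=|\psi_\infty^+||\psi_\infty^-|$. Its lift to the orbifold chart therefore extends to a nonzero $\Gamma$-invariant vector at the origin. This is impossible, and Step 2 is proved.

\medskip\noindent
{\it Step 3. The Weyl tensor is small.}

Let $p$ be as in Step 2. Interior estimates for $D\zeta=-i\zeta$, together with \eqref{energy}, give
\[
|\zeta|+\ell|\nabla\zeta|\le C\delta^{1/2}\ell^{-2}\quad\text{on }B(p,r\ell/2).
\]
Fix a small $\rho<r/2$. By \eqref{close}, the ball $B(p,\rho\ell)$ contains a point of $A$ at which $|\psi-e^{t/2}\phi|\le C_\rho\delta^{1/2}\ell^{-2}$. Also $|\nabla\psi|\le|\psi|+|\zeta|$. Choosing first $\rho$ and then $c$ small, we get $|\psi^\pm|\ge\frac12e^{-L/2}$ throughout this ball. By \eqref{zeta},
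\begin{equation}\label{Wsmall}
|W|\le C\delta^{1/2}\ell^{-3}\le Cc^{1/2}\le\mu/2\quad\text{on }B(p,\rho\ell).
\end{equation}

Within distance $1$ of $N$ we have $|W|\le C\delta$ by hypothesis. So $|W|\le\mu/2$ on a neighborhood of $\overline A$. By Lemma \ref{convex}, the embedding extends beyond $\tau$, and hence $\tau=L$. Finally we insert \eqref{Wsmall} into the Riccati equation, whose initial value is $S=I+O(\delta)$. This gives the estimate for the metric.
\end{proof}

\subsection{Proofs of the results on cusps}

\begin{proof}[Proof of Theorem \ref{noclosing}]
Use the constants of the two lemmas for the set $\mathcal K'$ of flat metrics within a factor $2$ of $\mathcal K$. Apply Lemma \ref{improve}, and then Lemma \ref{extend} with $L=10$ and $\delta=\ell^{10}$. We obtain a chart on $[-10,0]\times T$ with error $C\ell^2$. Centered at $t=-5$, it is a $(C\ell^2,e^{-10}\gamma')$-neck. Its inner side is $\Omega$ with a collar removed, so it again satisfies (P).

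We repeat the construction. The $j$-th neck has size $\ell_j=e^{-5j}\ell$ and, for $j\ge1$, error $\varepsilon_j\le C\ell_{j-1}^2$. At that step the flat metric changes by a relative amount at most $C\varepsilon_j$, apart from the factor $e^{-10}$. The sum of all these changes is at most $C(\varepsilon+\ell^2)$. If $\varepsilon_0$ and $\ell_0$ are small, the rescaled flat metrics stay in $\mathcal K'$ and the construction never stops. Moreover, the metrics $e^{10j}\gamma_j$ converge to a flat metric $\gamma'$, with relative error $C\sum_{i\ge j}\varepsilon_i$, where $\varepsilon_i$ is read as $\varepsilon$ for $i=0$.

Smooth each chart by Lemma \ref{smooth}. Consecutive charts overlap on an interval of length $1$, where they differ by a displacement of at most $C\varepsilon_j$. So they can be patched. The result is a proper embedding of $(-\infty,0]\times T$ satisfying the stated estimate. Its image is open and closed in the inner side, and is therefore all of it.
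\end{proof}

\begin{proof}[Proof of Corollary \ref{degeneration}]
For large $i$, the manifold $X_i$ contains a neck as in Theorem \ref{noclosing}, with $\mathcal K=\{\gamma\}$. If its torus does not separate, we lift it to the associated infinite cyclic cover. If no antiperiodic loop is null-homologous in $X_i$, then the inner side satisfies (P), so it is a cusp. But $X_i$ and its covers have injectivity radius bounded away from zero. This is a contradiction.
\end{proof}

\section{Uniqueness of fillings of nearly flat tori}\label{uniq}

Write $c_0=x^{-2}(dx^2+h_0)$ on $(0,\infty)\times T$. This is $c_{h_0}$ with $x=e^{-t}$.

\subsection{Every filling is close to the cusp}

\begin{prop}\label{near}
Let $h_i\to h_0$ smoothly, and let $(X_i,g_i)$ be spin fillings of $(T,[h_i])$ satisfying {\rm (P)}. For large $i$, the manifold $X_i$ is $(0,\infty)\times T$ and its second end is asymptotic to a cusp. In suitable coordinates,
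\[
\|g_i-c_0\|_{C^{10}}\to0,\qquad |g_i-g^{h_i}|_{C^{10}}\le o(1)\,x^2\ \text{ for }x\le s_2,
\]
where $s_2>0$ is fixed.
\end{prop}

\begin{proof}
By Proposition \ref{collarprop} and Lemma \ref{smooth}, there is a fixed collar with smoothed coordinates in which $|g_i-g^{h_i}|_{C^k}\le Cx^{5/2}$. After passing to a subsequence, $g_i$ converges locally on this collar to an Einstein metric $g_\infty$.

\medskip\noindent
{\it Step 1. The metric $g_\infty$ is hyperbolic.}

Fix a small $a>0$ and let $N=\{x=a\}$. On $N$, the induced metric is within $Ca^{5/2}+o(1)$ of $a^{-2}h_0$ in $C^1$, and $|H-3|$ obeys the same bound. Let $\phi$ be the spinor \eqref{phi} multiplied by $a^{-1/2}$.

The term $H-3$ in \eqref{W} is too large to estimate pointwise. However, \eqref{gauss} gives
\[
H-3=\tfrac14(R_N+|S^\circ|^2)-\tfrac16(H-3)^2,
\]
and the Lichnerowicz formula on $N$ gives
\[
\tfrac14\int_NR_N|\phi|^2=\int_N\big(|D_N\phi|^2-|\nabla^N\phi|^2\big).
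\]
Therefore the spinor $\psi_i$ of Lemma \ref{witten} satisfies
\[
\int|\hn\psi_i|^2\le C\int_N\big(|\nabla^N\phi|^2+(H-3)^2|\phi|^2\big)\le Ca^{-4}\big(a^5+o(1)\big).
\]
Letting $a=a_i\to0$ slowly, we arrange that $\|\hn\psi_i\|_{L^2}\to0$.

These spinors do not tend to zero. Indeed $x^{1/2}|\psi_i|\ge1$ at $x=a_i$, and
\[
\big|x\p_x|\psi_i|\big|\le(1+Cx^{5/2})\big(\tfrac12|\psi_i|+|\hn\psi_i|\big).
\]
It follows that
\[
x^{1/2}|\psi_i|(x,y)\ge c-C\int_{a_i}^x\xi^{-1/2}|\hn\psi_i|(\xi,y)\,d\xi .
\]
The last integral tends to zero in $L^2(T)$, by the Cauchy--Schwarz inequality. So the $L^2$ norms of $\psi_i$ on a fixed compact slab are bounded below.

Dividing by these norms and passing to a limit, we obtain a nonzero solution of $\hn\psi=0$ for $g_\infty$. Neither $\psi^+$ nor $\psi^-$ can vanish on an open set, since the equation would then force both to vanish. Since $\widehat R\psi=0$, we conclude that $W[g_\infty]=0$.

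\medskip\noindent
{\it Step 2. The collar converges to the cusp metric.}

By Step 1, $W[g_i]\to0$ locally uniformly on a fixed collar, and $|W[g_i]|\le Cx^{5/2}$. Dominated convergence in \eqref{ode} gives $|g_i-g^{h_i}|\le o(1)x^2$ in normal coordinates. The curvature of $g^{h_i}$ is within $o(1)x^3$ of the hyperbolic one. So Lemma \ref{smooth} gives the same bound in $C^k$, in newly smoothed coordinates.

\medskip\noindent
{\it Step 3. The rest of the manifold.}

A fixed slab of the collar now satisfies the hypothesis of Lemma \ref{extend}, with $\ell=1$, with $\gamma$ a fixed multiple of $h_0$, and with $\delta\to0$. So the chart extends inward by any fixed length $L$, with error $o(1)$. Let $L=L_i\to\infty$ slowly. The far end of this chart is a neck of fixed shape whose error and size both tend to zero. By Theorem \ref{noclosing}, its inner side is a cusp. Smoothing and patching the charts gives the required coordinates.

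Every subsequence has a further subsequence with these properties, so they hold for the whole sequence.
\end{proof}

\subsection{The gauged Einstein equation}

Following Biquard \cite{Bi}, we put
\[
\beta_{\tilde g}(g)=\delta_{\tilde g}g+\tfrac12d\tr_{\tilde g}g,\qquad
\Phi(g,\tilde g)=\Ric[g]+3g+\delta_g^*\beta_{\tilde g}(g).
\]
The derivative of $\Phi(\cdot,c_0)$ at $c_0$ is $\frac12\mathcal L$, where
\[
\mathcal L\kappa=\nabla^*\nabla\kappa-2\kappa+2(\tr\kappa)c_0 .
\]
For a weight $\omega$, let $C^{j,\alpha}_\omega=\omega\,C^{j,\alpha}$. The next lemma is the maximum principle argument of Graham and Lee \cite{GL}.

\begin{lemm}\label{linear}
For $\omega=x^{7/4}$, the operator $\mathcal L:C^{2,\alpha}_\omega\to C^{0,\alpha}_\omega$ on $(0,\infty)\times T$ is an isomorphism.
\end{lemm}

\begin{proof}
Kato's inequality gives $(-\Delta-2)|\kappa|\le|\mathcal L\kappa|$. Also
\[
(-\Delta-2)x^b=(b-1)(2-b)x^b,
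\]
which is positive for $1<b<2$. Solving Dirichlet problems on an exhaustion by slabs, with the barrier $x^{7/4}$, and using Schauder estimates, we obtain surjectivity. The barrier $x^{13/8}+x^{15/8}$ dominates $x^{7/4}$ at both ends, which gives injectivity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We divide the proof into two steps.

\medskip\noindent
{\it Step 1. Uniqueness and the structure of the filling.}

By Proposition \ref{near}, we may choose $\mathcal U$ so that every spin filling satisfying (P) is $\R\times T$ with a cusp. Let $g$ and $g'$ be two such fillings of the same $h\in\mathcal U$. By the same proposition, after shrinking $\mathcal U$, both are as close to $c_0$ as we wish. Their difference is as small as we wish in $C^{10}$ with the weight
\[
\omega_0=\frac{x^2}{1+x^2}.
\]

We first fix the gauge. The linearization of $Z\mapsto\beta_g(\exp(Z)^*g)$ at $Z=0$ is $\nabla^*\nabla+3$. For $c_0$ we have
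\[
\Delta\omega_0=-\omega_0(1-\omega_0)(2+8\omega_0)\le0 .
\]
Thus $(-\Delta_g+3)\omega_0\ge2\omega_0$. By the maximum principle, $\nabla^*\nabla+3:C^{3,\alpha}_{\omega_0}\to C^{1,\alpha}_{\omega_0}$ has a uniformly bounded inverse. The implicit function theorem gives a small $Z\in C^{3,\alpha}_{\omega_0}$ with $\beta_g(\exp(Z)^*g')=0$. The diffeomorphism $\exp(Z)$ extends to the identity on the conformal infinity.

The tensor $\kappa=\exp(Z)^*g'-g$ is small in the unweighted space $C^{2,\alpha}$. It also belongs to $C^{2,\alpha}_\omega$ for $\omega=x^{7/4}$, because $\omega_0\le\omega$. From $\Phi(g+\kappa,g)=\Phi(g,g)=0$ we get
\[
\|\mathcal L\kappa\|_{C^{0,\alpha}_\omega}\le C\big(\|g-c_0\|_{C^{10}}+\|\kappa\|_{C^{2,\alpha}}\big)\|\kappa\|_{C^{2,\alpha}_\omega}.
\]
By Lemma \ref{linear}, $\kappa=0$.

\medskip\noindent
{\it Step 2. Existence.}

As in \cite{An06,Ba}, the flat metric at the end of the cusp must be allowed to vary. Let $\chi(x)$ vanish for $x\le1$ and equal $1$ for $x\ge2$. Put
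\[
g_h=c_0+(1-\chi)x^{-2}(h-h_0),\qquad \omega_1=\min(x^{7/4},x^{-1/4}).
\]
Let $\mathcal V$ be the space of tensors $\chi x^{-2}u$, where $u$ is parallel and trace-free on $(T,h_0)$.

For small $v\in\mathcal V$, the metric $c_0+v$ is a hyperbolic cusp with $\beta_{c_0}(c_0+v)=0$ on $\{x\ge2\}$. Also $\Phi(g_h,g_h)=O(x^2)$ near $x=0$. Hence
\[
(h,v,\kappa)\longmapsto\Phi(g_h+v+\kappa,g_h)
\]
is a $C^1$ map with values in $C^{0,\alpha}_{\omega_1}$, for $h\in C^{10}$ near $h_0$ and small $(v,\kappa)\in\mathcal V\oplus C^{2,\alpha}_{\omega_1}$. Its derivative in $(v,\kappa)$ at $(h_0,0,0)$ is $\frac12\mathcal L$, which is injective by Lemma \ref{linear}.

To prove surjectivity, let $f\in C^{0,\alpha}_{\omega_1}$, and solve $\mathcal L\kappa=f$ with the weight $x^{7/4}$. Write $\kappa=\bar\kappa+\kappa^\perp$, where $\bar\kappa$ is the average over translations of $T$. For $x\ge1$ the level tori have diameter $O(1/x)$, so
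\[
|\kappa^\perp|\le Cx^{-2}x^{7/4}=Cx^{-1/4}.
\]
Schauder estimates then give $\kappa^\perp\in C^{2,\alpha}_{\omega_1}$.

The average $\bar\kappa$ solves a system of Euler equations. Its indicial roots \cite{GL} are $0$ and $3$ on tangential trace-free tensors, $-1$ and $4$ on mixed tensors, and $(3\pm\sqrt{33})/2$ on the rest. The only one of these in $[-1/4,7/4]$ is $0$. Therefore $\bar\kappa\in\mathcal V\oplus C^{2,\alpha}_{\omega_1}$.

The implicit function theorem now gives a solution $g$ of $\Phi(g,g_h)=0$ for every $h$ near $h_0$. The form $\xi=\beta_{g_h}(g)$ tends to zero at both ends, and by the Bianchi identity $\nabla^*\nabla\xi=\Ric[g](\xi)$. Since $\Ric[g]<0$, the maximum principle gives $\xi=0$. So $g$ is Einstein.

Near $x=0$ the usual boundary regularity theory applies. Comparison with the asymptotic solution of \cite{GL} raises the weight to any number less than $3$, as in \cite{Lee}, so the end has a $C^2$ compactification. By \cite{CDLS} it has a smooth compactification, with conformal infinity $[h]$. Finally, $\R\times T$ is spin and satisfies (P). This completes the proof of Theorem \ref{main}, and hence of Corollary \ref{nonexist}.
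\end{proof}

\end{document}
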